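\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem*{conj}{Conjecture}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title{ON CHARACTER CONDUCTORS AND THE $p$-PART OF THE DEGREE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}\par\medskip\noindent
Let $\chi$ be an irreducible character of a finite group, let $p$ be a prime, and let $p^f>1$ be the $p$-part of the conductor of $\chi$. In 2026, N.~N.~Hung, G.~Navarro and P.~H.~Tiep conjectured that the degree of $\Q_{p^f}(\chi)$ over $\Q_p(\chi)$ divides $\chi(1)$. We prove this for all finite groups and all primes, including $p=2$, except in the single case where $p^f=8$ and $\chi(1)\equiv2\pmod 4$. We reduce that case to a search through finitely many character tables. Outside that case, this determines the fields of values of the irreducible characters whose degree has a given $p$-part.

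\medskip\noindent\textit{Keywords:} Character conductors, fields of values, character degrees, groups of Lie type.

\noindent\textit{MSC2020:} 20C15, 20C33

\section{Introduction}

Groups are finite, apart from algebraic groups, which are printed in boldface. The values of a character $\chi$ generate a field $\Q(\chi)$. Its conductor $c(\chi)$ is the least $n$ for which $\Q(\chi)$ lies in $\Q_n=\Q(e^{2\pi i/n})$. The compositum of $\Q_n$ and $\Q(\chi)$ is written $\Q_n(\chi)$, and $m_p$ is the $p$-part of an integer $m$.

In 2019, I.~M.~Isaacs, M.~W.~Liebeck, G.~Navarro and P.~H.~Tiep \cite{ILNT} found that an irreducible character of odd degree cannot have an arbitrary field of values. In 2021, Navarro and Tiep \cite{NT} determined the fields that do occur, and they conjectured an analogue for degrees prime to an odd prime $p$. Isaacs and Navarro then asked whether, for every $\chi\in\Irr(G)$ with $c(\chi)_p=p^f>1$, the restriction to a Sylow $p$-subgroup $P$ satisfies $|\Q_{p^f}:\Q_p(\chi_P)|\le\chi(1)_p$. Y.~Zhou and H.~Liu \cite{ZL} proved this for $p$-solvable groups. The main application of their inequality is to the following statement, which is Conjecture~B of N.~N.~Hung, Navarro and Tiep \cite{HNT}.

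\begin{conj}
Let $\chi\in\Irr(G)$, let $p$ be a prime, and let $c(\chi)_p=p^f$, where $f\ge1$. Then $|\Q_{p^f}(\chi):\Q_p(\chi)|$ divides $\chi(1)$.
\end{conj}

In \cite{HNT} this is proved for $p$-solvable groups, alternating groups, general linear and unitary groups, and some special linear and unitary groups. We treat arbitrary groups.

\begin{thmA}
Let $\chi\in\Irr(G)$, where $G$ is any finite group, and let $p$ be any prime. Write $c(\chi)_p=p^f$, where $f\ge1$. Then
\[
|\Q_{p^f}(\chi):\Q_p(\chi)|\ \text{ divides }\ \chi(1),
\]
except possibly when $p^f=8$ and $\chi(1)\equiv2\pmod4$.
\end{thmA}

The prime $2$, which motivated the conjecture, needs the most work, because $\Gal(\Q_{2^f}/\Q)$ is not cyclic. As an illustration, if $16\mid c(\chi)$ and $\sqrt{-1},\sqrt{2},\sqrt{-2}\notin\Q(\chi)$, then Theorem~A gives $8\mid\chi(1)$.

In the excluded case the index is at most $4$, and only finitely many groups matter. Let $\cX$ consist of $F_4(2)$ and of the quasisimple groups that are quotients neither of $2.A_n$ with $n\ge8$ nor of a simply connected group of Lie type. Thus $\cX$ is a finite set, made up of $F_4(2)$, the Tits group, the covers of $A_7$ and of the sporadic groups, and exceptional covers of groups of Lie type.

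\begin{thmB}
If the conjecture fails for some group, then it fails with $p=2$ for the natural character of a linear group $S\langle x\rangle\le\GL(V)$, where $S\in\cX$ is irreducible on $V$, $\dim V\equiv2\pmod4$, and $x$ normalizes $S$ and satisfies $x^2\in\pm S$.
\end{thmB}

The characters in Theorem~B are those of the groups $S$ and $S.2$, with the values outside $S$ possibly multiplied by $i$. One has to look for a field of values that meets $\Q_8$ in $\Q$ and has conductor divisible by $8$. We have not carried out this search, so we do not claim the conjecture in the excluded case. We also do not settle the question of Isaacs and Navarro on $\chi_P$.

Theorem~A of \cite{HNT} constructs characters with prescribed fields, and together with our Theorem~A it gives the following classification. For $b=0$ and odd $p$, this contains Conjecture~B3 of \cite{NT}.

\begin{corC}
Let $E$ be an abelian number field whose conductor has $p$-part $p^f$, and let $b\ge0$. Assume that $(p,f,b)\ne(2,3,1)$. Then $E=\Q(\chi)$ for an irreducible character $\chi$ of some group with $\chi(1)_p=p^b$ if and only if $|E\Q_{p^f}:E|_p\le p^b$.
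\end{corC}

The proofs use the classification of finite simple groups. The passage to quasi-primitive characters follows \cite{Cram,HNT}. Bounding a Galois orbit by the index of a semisimple centralizer is the idea of the proof for $\GL_n(q)$ in \cite{HNT}. Lemma~\ref{lem:div} is modelled on an argument of M.~Brou\'e and J.~Michel \cite{BM}, and Section~\ref{sec:twice} is influenced by the work on odd degrees in \cite{MS,SF}.

\section{Comparing two Galois actions}

Fix a prime $p$. For an irreducible character $\chi$ with $c(\chi)_p=p^f$, put $\iota(\chi)=|\Q_{p^f}(\chi):\Q_p(\chi)|$ if $f\ge1$, and $\iota(\chi)=1$ if $f=0$. Call $\chi$ \emph{exceptional} if $p^f=8$, $\chi(1)\equiv2\pmod4$ and $\iota(\chi)=4$. We use two known results, \cite[Theorem~A1]{NT} and \cite[Theorem~D(a)]{HNT} (the second also follows from \cite{ZL}):
\begin{align}
&\text{if $p=2$ and $\chi(1)$ is odd, then $\Q_{2^f}\subseteq\Q(\chi)$;}\label{eq:odd}\\
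&\text{if $\chi$ is a character of a solvable group, then $\iota(\chi)\mid\chi(1)$.}\label{eq:solv}
\end{align}

The letters $\sigma,\kappa,\tau$ always denote elements of the Sylow $p$-subgroup of $\Gal(\Q^{\rm ab}/\Q)$, subject to the following conventions.
\begin{itemize}
\item $\sigma$ fixes the roots of unity of $p'$-order, and it fixes $i$ if $p=2$.
\item $\kappa$ fixes the roots of unity of $p$-power order.
\item $\tau$ is used only when $p=2$, and $i^\tau=-i$.
\end{itemize}
We write $|\chi|_\kappa$ for the length of the $\langle\kappa\rangle$-orbit of $\chi$. It is a power of $p$.

\begin{lem}\label{lem:iota}
Let $\chi\in\Irr(G)$ and $c(\chi)_p=p^f$.

\textup{(a)} If $\chi^\sigma=\chi^\kappa$, then $|\chi|_\kappa$ is the order of $\sigma$ on $\Q_{p^f}$, and it divides $\iota(\chi)$. If also $p=2$, $f>0$ and $\chi^\tau=\chi$, then $2|\chi|_\kappa$ divides $\iota(\chi)$.

\textup{(b)} We can choose $\sigma$ and $\kappa$ with $\chi^\sigma=\chi^\kappa$ and $\iota(\chi)=|\chi|_\kappa$, unless $p=2$, $f>0$ and $i\notin\Q(\chi)$. In that case we can choose them with $\iota(\chi)=2|\chi|_\kappa$, and some $\tau$ fixes $\chi$.
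\end{lem}

\begin{proof}
By the definition of the conductor, $\sigma$ fixes $\chi$ if and only if it fixes $\Q_{p^f}$. Thus we may assume that $f>0$. Let $H$ be the Sylow $p$-subgroup of the stabilizer of $\chi$ in $\Gal(\Q^{\rm ab}/\Q)$. Then $\iota(\chi)$ is the order of the image of $H$ in $\Gal(\Q_{p^f}/\Q)$. The elements of $H$ (those fixing $i$, if $p=2$) are the products $\sigma\kappa^{-1}$ with $\chi^\sigma=\chi^\kappa$. Their images form a cyclic group, and the image of $\sigma\kappa^{-1}$ has order $|\chi|_\kappa$. This cyclic group is the whole image of $H$ unless $p=2$ and $i\notin\Q(\chi)$. In that case $f\ge2$, and its index is $2$.
\end{proof}

\begin{lem}\label{lem:ext}
Let $N\lhd G$, and let $\rho\in\Irr(G)$ restrict to $\theta\in\Irr(N)$. Suppose that $\theta^\kappa=\theta$ and $\rho^\kappa=\mu\rho^\sigma$, where $\mu$ is linear of $p$-power order. Then $\rho^\kappa=\nu\rho$, where $\nu$ is a linear character of $G/N$ of $p$-power order, and $|\rho|_\kappa=o(\nu)$ divides $\theta(1)$. If $p=2$ and $\rho^\tau=\rho$, then $\nu^2=1$.
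\end{lem}

\begin{proof}
By Gallagher's theorem, $\rho^\kappa=\nu\rho$ for a unique $\nu$. Then $\rho^\sigma=\mu^{-1}\nu\rho$. Iterating this $n$ times, where $n$ is a large power of $p$, gives $\rho=\nu_{p'}^n\rho$. Hence $\nu_{p'}=1$. So $\kappa$ fixes $\nu$, and $|\rho|_\kappa=o(\nu)$.

Choose a $p$-element $y$ such that $\nu(y)$ has order $o(\nu)$. Since $\kappa$ fixes $\rho_{\langle y\rangle}$, multiplication by $\nu$ permutes the linear constituents of $\rho_{\langle y\rangle}$, in orbits of length $o(\nu)$. Thus $o(\nu)\mid\theta(1)$. Finally, if $\tau$ fixes $\rho$, then it fixes $\rho^\kappa$ and $\nu$, and so $\nu^2=1$.
\end{proof}

We deduce Theorems~A and~B from the next result, which is proved in Section~\ref{sec:simple}.

\begin{thm}\label{thm:simple}
Let $S\le\GL(V)$ be an irreducible quasisimple group with character $\theta$. Let $x\in\GL(V)$ be a $p$-element normalizing $S$, and let $\rho$ be the character of $S\langle x\rangle$. Suppose that $\theta^\sigma=\theta^\kappa$.

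\textup{(a)} $|\rho|_\kappa$ divides $\theta(1)$.

\textup{(b)} Suppose that $p=2$, that $\theta(1)$ is even, and that $\rho^\sigma=\rho^\kappa$ and $\rho^\tau=\rho$. Then either $2|\rho|_\kappa$ divides $\theta(1)$, or else $S\in\cX$, $x^2\in\pm S$, $\rho$ is exceptional, and $\sigma$ acts nontrivially on $\Q_8$.
\end{thm}

The linear character in the following proposition is what makes the induction work.

\begin{prop}\label{prop:twist}
Let $\chi\in\Irr(G)$, and suppose that $\chi^\kappa=\mu\chi^\sigma$, where $\mu$ is linear of $p$-power order. Then $|\chi|_\kappa$ divides $\chi(1)$.
\end{prop}

\begin{proof}
We use induction on $|G:Z(G)|$. The map $\varphi\colon\psi\mapsto(\mu\psi^\sigma)^{\kappa^{-1}}$ permutes the irreducible characters of each subgroup of $G$. It has $p$-power order, commutes with conjugation and induction, and fixes $\chi$. Its $n$th power has the same form, with $\sigma^n$ and $\kappa^n$ in place of $\sigma$ and $\kappa$.

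Suppose that $N\lhd G$ and that a constituent $\theta$ of $\chi_N$ is not $G$-invariant. The orbits of $\varphi$ on the $G$-conjugates of $\theta$ have a common length $n$, which divides $|G:G_\theta|_p$. Then $\varphi^n$ fixes the Clifford correspondent $\psi$ of $\chi$. By induction, $\kappa^{n\psi(1)_p}$ fixes $\psi$, and hence it fixes $\chi$.

We can thus assume that $\chi$ is quasi-primitive. Since $\mu$ is trivial on $\ker\chi$, we can assume that $\chi$ is faithful. If $\chi$ is linear, then $\kappa$ fixes it. Otherwise the generalized Fitting subgroup is not central. So $G$ has a noncentral normal subgroup $N$ which either has prime power order or is the product of a conjugacy class $S_1,\dots,S_t$ of components. Let $\theta$ be the irreducible constituent of $\chi_N$. Then $\varphi$ fixes $\theta$.

Apply the construction of \cite[Theorem~5.6]{Na} to the constituent of $\chi_{NZ(G)}$. This allows us to replace $G$ by a central extension, in which $N$ is still normal and $Z(G)$ is still central, and to which $\theta$ extends. The extensions of $\theta$, taken modulo linear characters of $G/N$ of $p$-power order, form a set of $p'$-size. So there is an extension $\rho$ with $\rho^\kappa=\mu_1\rho^\sigma$, where $\mu_1$ is linear of $p$-power order. By Gallagher's theorem,
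\begin{equation}\label{eq:factor}
\chi=\rho\beta,\qquad\beta\in\Irr(G/N),\qquad\beta^\kappa=\mu\mu_1^{-1}\beta^\sigma.
\end{equation}
By induction, $|\beta|_\kappa\mid\beta(1)$. It remains to show that $|\rho|_\kappa\mid\theta(1)$.

If $N$ has prime power order, then $\kappa$ fixes $\theta$. This is clear if $N$ is a $p$-group, and otherwise $\theta^\kappa=\theta^\sigma=\theta$. So Lemma~\ref{lem:ext} applies.

In the other case, write $\theta=\theta_1\cdots\theta_t$ with $\theta_j\in\Irr(S_j)$, so that $\theta_j^\sigma=\theta_j^\kappa$. We prove that
\begin{equation}\label{eq:comp}
|\rho|_\kappa\ \text{ divides }\ n=\theta_1(1)_p.
\end{equation}
By Theorem~\ref{thm:simple}(a), $\kappa^n$ fixes $\theta$. By Lemma~\ref{lem:ext}, $\rho^{\kappa^n}=\nu\rho$ with $\nu$ of $p$-power order. Let $y$ be a $p$-element. Since $\theta$ is irreducible, $\rho(yg)\neq0$ for some $g\in N$. Now $y$ permutes the tensor factors $V_j$ affording the $\theta_j$, and so
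\[
\rho(yg)=\zeta\prod_j\tr(x_jg_j),
\]
with one factor for each cycle of $y$. Here $\zeta$ is a root of unity of $p$-power order, $g_j$ lies in the image of $S_j$ in $\GL(V_j)$, and $x_j$ is a $p$-element normalizing this image. By Theorem~\ref{thm:simple}(a), $\kappa^n$ fixes every factor. Hence $\nu(y)=1$ for all $y$, and \eqref{eq:comp} follows.
\end{proof}

\begin{proof}[Proof of Theorems A and B, assuming Theorem~\ref{thm:simple}]
Suppose that $\iota(\chi)\nmid\chi(1)$. We show by induction on $|G:Z(G)|$ that $\chi$ is exceptional and that the second alternative of Theorem~\ref{thm:simple}(b) occurs for some group.

By Lemma~\ref{lem:iota}(b) and Proposition~\ref{prop:twist}, we have $p=2$. Moreover, there are $\sigma,\kappa,\tau$ such that $H=\langle\sigma\kappa^{-1},\tau\rangle$ fixes $\chi$ and $\iota(\chi)=2|\chi|_\kappa$. By \eqref{eq:odd}, $\chi(1)$ is even, so $|\chi|_\kappa>1$. If we show that $f\le3$, then $\iota(\chi)\le4$, and $\chi$ is exceptional.

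Suppose that $\chi$ is induced from a Clifford correspondent $\psi\in\Irr(G_\theta)$, where $G_\theta<G$. Then $\Q(\chi)\subseteq\Q(\psi)$, and the degree of this extension divides $|G:G_\theta|$ by \cite[Lemma~1.1]{Cram}. Hence $\iota(\chi)$ divides $|G:G_\theta|\iota(\psi)$, and so $\iota(\psi)\nmid\psi(1)$. By induction $\psi$ is exceptional, and $f\le3$.

We can thus assume that $\chi$ is faithful and quasi-primitive, and we factor $\chi=\rho\beta$ as in \eqref{eq:factor}. Now $|\chi|_\kappa\le\max(\rho(1)_2,\beta(1)_2)$, so one of the two factors has odd degree. Consider the factorizations in which this factor has determinant of odd order. They exist. This is clear for $\beta$. If $\theta(1)$ is odd, then $N$ is not a $2$-group, because $\theta$ is faithful and nonlinear, and so $\det\theta$ has odd order. The number of these factorizations is odd, and so we can assume that $H$ fixes $\rho$ and $\beta$. By \eqref{eq:odd}, the factor of odd degree has odd conductor. It is therefore fixed by $\sigma$ and by $\kappa$.

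If this factor is $\rho$, then $\iota(\beta)\nmid\beta(1)$ by Lemma~\ref{lem:iota}(a). By induction $\beta$ is exceptional, and $f\le3$.

Suppose that it is $\beta$. Then $2|\rho|_\kappa\nmid\theta(1)$. By Lemma~\ref{lem:ext}, applied to a power of $\kappa$, there is a $2$-element $x$ such that $\rho'=\rho_{N\langle x\rangle}$ satisfies $|\rho'|_\kappa=|\rho|_\kappa$. By Lemma~\ref{lem:iota}(a) and \eqref{eq:solv}, $N$ is not solvable. By \eqref{eq:comp}, we have $t=1$. So the second alternative of Theorem~\ref{thm:simple}(b) holds for $\rho'$. Then $|\chi|_\kappa=2$, and $\sigma$ has order $2$ on $\Q_{2^f}$ and is nontrivial on $\Q_8$. Hence $f=3$.
\end{proof}

\section{Proof of Theorem~\ref{thm:simple}}\label{sec:simple}

Let $\bG$ be a simple simply connected algebraic group in characteristic $r$, with a Steinberg endomorphism $F$ and dual group $\bG^*$. We refer to \cite{GM} for the rational Lusztig series $\cE(\bG^F,s)$. A Galois automorphism that raises roots of unity to the $k$th power maps $\cE(\bG^F,s)$ to $\cE(\bG^F,s^k)$. Every degree in $\cE(\bG^F,s)$ is divisible by $|\bG^{*F}:C_{\bG^*}(s)^F|_{r'}$.

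\begin{lem}\label{lem:cond}
Let $p\neq r$, let $\bL$ be an $F$-stable Levi subgroup of $\bG$, possibly $\bG$ itself, and let $\chi\in\cE(\bL^F,s)$. If $\sigma$ fixes the $o(s)$th roots of unity, then $\chi^\sigma=\chi$.
\end{lem}

\begin{proof}
We use induction on $\dim\bL$. Lusztig induction commutes with $\sigma$. If $C_{\bL^*}(s)$ lies in a proper Levi subgroup, then $\pm\chi$ is Lusztig induced from a character with the same label $s$. So we may assume that $s$ is quasi-isolated.

Let $tu$ be the Jordan decomposition of an element of $\bL^F$. If $C^\circ_{\bL}(t)$ lies in a proper $F$-stable Levi subgroup $\mathbf M$, then $\chi(tu)=({}^*\!R^{\bL}_{\mathbf M}\chi)(tu)$ by \cite[Corollary~12.6]{DM}, and induction applies. So we may assume that $t$ is isolated.

The group $[\bL,\bL]$ is simply connected and has at most one simple factor $\bL_0$ that is not of type $A$. Put $\bL_0=1$ if there is none. We can write $t=zt_0$, where $z\in Z(\bL)$ and $t_0$ is isolated in $\bL_0$. Isolated elements of $\bL_0$ correspond to vertices of the fundamental alcove, and their orders divide $60$. Let $\sigma$ act on the $|\bL^F|$th roots of unity as the $(1+n)$th power, where $n$ is divisible by $60$, $o(s)$ and $|\bL^F|_{p'}$. If $(\bT,\lambda)$ belongs to the series of $\chi$, then
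\[
\chi(tu)^\sigma=\chi(z^ntu)=\lambda(z^n)\chi(tu).
\]

Represent $s$ by $v\in X(\bT)\otimes\Q$, so that $\lambda$ is the restriction of $(F-1)v\in X(\bT)$ to $\bT^F$. Then $\xi=nv$ lies in $X(\bT)$, and $\lambda(z^n)=\xi(d)$, where
\[
d=F(z)z^{-1}=t_0F(t_0)^{-1}\in Z(\bL_0).
\]
The image of $s$ in the adjoint group dual to $\bL_0$ is quasi-isolated. By the classification in \cite{Bon}, its lifts to the simply connected cover have order dividing $60$, unless $\bL_0$ has type $D_m$ with $m$ odd. Outside this case, $\xi$ restricts to an element of the root lattice of $\bL_0$, and $\xi(d)=1$.

In the remaining case, the lifts to $\mathrm{SO}_{2m}$ have order dividing $4$, so $\xi$ is trivial on the kernel of $\mathrm{Spin}_{2m}\to\mathrm{SO}_{2m}$. The eigenvalues of $t_0$ in $\mathrm{SO}_{2m}$ are $1$ and $-1$, with even multiplicities. These are unequal because $m$ is odd, and they are the same for $F(t_0)$. Hence $d$ lies in that kernel, and again $\xi(d)=1$.
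\end{proof}

For $\theta\in\cE(\bG^F,s)$, put $D=|\bG^{*F}:C_{\bG^*}(s_p)^F|_p$.

\begin{lem}\label{lem:div}
Let $p\ne r$ and $S=\bG^F\lhd A$, where $A/S$ is a cyclic $p$-group. Let $\rho\in\Irr(A)$ extend $\theta$. Suppose that $\nu\in\Irr(A/S)$ and that $\nu\rho$ agrees with $\rho$ on all $\{p,r\}$-elements. Then $o(\nu)D$ divides $\theta(1)$.
\end{lem}

\begin{proof}
Let $\cE$ be the union of the series $\cE(S,s')$ for which $s'_p$ is $\bG^{*F}$-conjugate to $s_p$. All degrees in $\cE$ are divisible by $D$, so
\[
\psi=\frac1D\sum_{\chi\in\cE}\chi(1)\chi
\]
is a character of $S$. It is $A$-invariant, and hence it is the restriction of a character $\hat\psi$ of $A$.

The regular character of $S$ is a linear combination of the characters $R_{\bT}^{\bG}(\mathrm{reg}_{\bT^F})$. So $\psi$ is a linear combination of characters $R_{\bT}^{\bG}(\phi)$, where $\phi$ is the sum of a coset of the group of $p'$-order characters of $\bT^F$. Such a $\phi$ vanishes off the $p$-elements. By the character formula, $\psi$ vanishes off the $\{p,r\}$-elements.

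Let $\rho^\circ$ agree with $\rho$ on $\{p,r\}$-elements and vanish elsewhere. By Brauer's characterization of characters, a $p'$-multiple of $\rho^\circ$ is a generalized character. Now
\[
\theta(1)/D=[\theta,\psi]=[\rho^\circ,\psi^A]=\sum_{\lambda\in\Irr(A/S)}[\rho^\circ,\lambda\hat\psi].
\]
The terms are $p$-integral. Since $\nu\rho^\circ=\rho^\circ$, they are constant on the cosets of $\langle\nu\rangle$.
\end{proof}

We take the following data on the groups in $\cX$ from \cite{Atlas}.

\begin{lem}\label{lem:atlas}
Let $S\in\cX$ be an irreducible subgroup of $\GL(V)$ with character $\theta$. Let $A_0$ be $S$, or an extension $S.2\le\GL(V)$ that induces an outer automorphism. Let $\ell$ be a prime.

\textup{(a)} If $p$ is odd and $\ell\equiv1\pmod p$, then $S$ has no element of order $p^2\ell$.

\textup{(b)} The stabilizer of $\theta$ in $\mathrm{Out}(S)$ has no element of order $4$.

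\textup{(c)} If $\ell\equiv1\pmod4$, then $A_0$ has no element of order $16\ell$.

\textup{(d)} Suppose that $\theta(1)\equiv2\pmod4$, and that $g\in A_0$ is not a $2$-element modulo scalars. Then the conductor of $\tr(g)$ is not divisible by $16$.
\end{lem}

Parts (a) and (c) concern element orders only. In (b), only $S/Z(S)=U_4(3)$ has an outer automorphism of order $4$, and that automorphism fixes no nontrivial character of the $3$-part of the multiplier. In (d), elements with $16\mid o(g)$ can occur only in $B$, $M$ and $Fi_{24}$, where every character value is rational or quadratic.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Put $A=S\langle x\rangle$. Since $A/S$ is a $p$-group, $\rho^\kappa=\mu\rho^\sigma$ with $\mu$ linear of $p$-power order. If $\kappa$ fixes $\theta$, then (a) holds by Lemma~\ref{lem:ext}. In that case (b) holds too, unless
\begin{equation}\label{eq:left}
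\theta^\kappa=\theta,\qquad\theta(1)\equiv2\pmod 4,\qquad\rho^\sigma=\rho^\kappa\ne\rho=\rho^\tau.
\end{equation}
If $p=2$ and $\theta(1)$ is odd, then $\kappa$ fixes $\theta$ by \eqref{eq:odd} and Lemma~\ref{lem:iota}(a). So we may assume that $\theta(1)$ is even when $p=2$.

\smallskip\noindent\emph{The groups in $\cX$.}
Let $p$ be odd. If $\kappa$ moves $\theta(g)$, then so does $\sigma$, and a power of $g$ contradicts Lemma~\ref{lem:atlas}(a). Thus $\kappa$ fixes $\theta$.

Let $p=2$. By Lemma~\ref{lem:atlas}(b), we have $x=\zeta x_0$, where $\zeta$ is a root of unity of $2$-power order and $A_0=S\langle x_0\rangle$ is as in that lemma. On the character $\rho_0$ of $A_0$, the automorphisms $\kappa^2$ and $\sigma^2$ agree. So they fix $\rho_0$ by Lemma~\ref{lem:atlas}(c). Hence $|\rho|_\kappa\le2$, and (a) follows.

In (b), we may assume that $\theta(1)\equiv2\pmod4$ and $|\rho|_\kappa=2$. Since $\tau$ fixes the value $\rho(x^2x_0^{-2})=\zeta^2\theta(1)$, we have $\zeta^4=1$ and $x^2\in\pm S$. Now $\kappa$ fixes the central character of $\theta$. So a value of $\rho$ that is moved by $\kappa$, and hence by $\sigma$, is covered by Lemma~\ref{lem:atlas}(d). It follows that $\sigma$ is nontrivial on $\Q_8$. By Lemma~\ref{lem:iota}(a), $c(\rho)_2=8$ and $\iota(\rho)=4$.

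\smallskip\noindent\emph{The groups $A_n$ and $2.A_n$, $n\ge8$.}
By the results of Frobenius and Schur (see \cite{HH}), each irreducible character of $2.A_n$ or $2.S_n$ has a field of values of degree at most $2$. If $p$ is odd, then $\kappa$ therefore fixes $\theta$. If $p=2$, then $|\rho|_\kappa\le2$. This suffices for $2.A_n$, because all faithful degrees of $2.A_8$ are divisible by $8$. The characters of $A_n$ have odd conductor and those of $S_n$ are rational, so $\kappa$ fixes $\rho$ when $S=A_n$.

\smallskip
For the remaining groups, we inflate $\rho$ and assume that $S=\bG^F$ and $A=S\rtimes\langle x\rangle$. Proposition~\ref{prop:twice} below shows that \eqref{eq:left} does not occur. So we are done whenever $\kappa$ fixes $\theta$.

\smallskip\noindent\emph{The case $p=r$.}
We show that $\sigma$, and hence $\kappa$, fixes $\theta$. For groups with connected centre, Jordan decomposition commutes with Galois automorphisms \cite{SV}. The same holds for the Suzuki and Ree groups, whose non-unipotent characters are uniform or are, up to sign, Lusztig induced from a Levi subgroup $C_{\bG^*}(s)$. By \cite{G03}, a unipotent character of a simple factor is fixed by $\sigma$ unless $p=2$, the factor has type $E_7$, $E_8$ or ${}^2F_4$, and the character has values in $\Q_8$.

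Suppose that $p$ is odd, or that $Z(\bG)\ne1$ and $p=2$, so that $\bG$ has type $A$ or $E_6$. Then $\sigma$ fixes a character over $\theta$ in a regular embedding. The number of constituents of its restriction to $S$ is prime to $p$, and so $\sigma$ fixes $\theta$.

Otherwise, let $\theta$ correspond to the pair $(s,\psi)$. If $\theta^\sigma\neq\theta$, then $\sigma$ moves the component $\psi_1$ of $\psi$ on the unique factor of type $E_7$, $E_8$ or ${}^2F_4$. The pairs $(s,\psi^\sigma)$ and $(s^\kappa,\psi^\kappa)$ are conjugate, and a conjugating element normalizes this factor and fixes its unipotent characters. So $\psi_1^\sigma=\psi_1^\kappa=\psi_1$, a contradiction.

\smallskip\noindent\emph{The case $p\ne r$.}
Let $\theta\in\cE(S,s)$, and let $p^b$ be the order of $\sigma$ on the group $\langle s_p\rangle$, on which it acts by a power map. By Lemma~\ref{lem:cond}, $\sigma^{p^b}$ fixes $\theta$, and so does $\kappa_1=\kappa^{p^b}$. We may therefore assume that $b\ge1$.

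Since $\theta^\sigma=\theta^\kappa$, the element $s_p^\sigma$ is conjugate to $s_p$. So $\sigma$ is induced by an element of the normalizer of $\langle s_p\rangle$, and $p^b\mid D$. In (b), the same applies to $\tau$, and we obtain $2^{b+1}\mid D$. Write $\rho^{\kappa_1}=\nu\rho$ as in Lemma~\ref{lem:ext}, so that $|\rho|_\kappa$ divides $p^bo(\nu)$. By Lemma~\ref{lem:div}, both (a) and (b) follow if $\kappa_1$ fixes $\rho(yu)$ for every $p$-element $y\in A$ and every unipotent $u\in C_S(y)$.

Now $\kappa_1$ acts on roots of unity of $r$-power order as a $k$th power, where $k$ is a square modulo every power of $r$. We can take $k=1$ if $r\le3$. Let $r\geq5$. By Steinberg's theorem on semisimple automorphisms, $C_S(y)$ is the group of fixed points of a Steinberg endomorphism of a connected reductive group. If $r$ is good for this group, then $u$ and $u^k$ are conjugate in $C_S(y)$ by \cite{TZ}, as required.

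The prime $r$ can be bad only if $S=E_8(q)$ and $r=5$. There we can take $k=1$ unless $p=2$ and $b=1$. In that case we use $\kappa^4$ in place of $\kappa_1$, and we find that $|\rho|_\kappa$ divides $4\theta(1)_2/D$. As $o(s_2)\ge8$, the centralizer of $s_2$ lies in a proper Levi subgroup. Its Weyl group has $2$-part at most $2^{10}$, while $|W(E_8)|_2=2^{14}$. Since $q\equiv1\pmod4$, the order formula gives $D\ge16$, and we are done.
\end{proof}

\section{Characters of twice odd degree}\label{sec:twice}

It remains to exclude \eqref{eq:left} for groups of Lie type. In this section $p=2$.

\begin{prop}\label{prop:twice}
Let $S=\bG^F$ be quasisimple, with $S\ne F_4(2)$, and let $A=S\rtimes\langle x\rangle$, where $x$ is a $2$-element. Then no $\rho\in\Irr(A)$ with irreducible restriction $\theta=\rho_S$ satisfies \eqref{eq:left}.
\end{prop}

\begin{proof}
Suppose that $\rho$ does. By Lemma~\ref{lem:ext},
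\begin{equation}\label{eq:signs}
\rho^\sigma=\rho^\kappa=\mu\rho,\qquad\rho^\tau=\rho,
\end{equation}
where $\mu$ is the character of order $2$ of $A/S$. Since $\kappa$ moves $\rho$, the element $x$ induces an outer automorphism. In particular, $S$ is not a Suzuki or Ree group, and it is not $\mathrm{Sp}_{2n}(2)$. Let $B=UT$ be the standard Borel subgroup of $S$, and let $N$ be the group of $F$-fixed points in the normalizer of its torus. Replacing $x$ by another $2$-element of $xS$, we may assume that $x$ normalizes $U$, $T$ and $N$.

\smallskip\noindent\emph{Step 1. The characteristic $r$ is odd.}
Suppose that $r=2$. By \cite{Ho}, $U/U'$ is the direct product of the images of the simple root subgroups, of orders $q_1,q_2,\dots$. The regular unipotent elements of $U$ are those with all components nontrivial. For a character $\psi$ of $U$, put
\[
\Sigma(\psi)=|U'|^{-1}\sum_{u\text{ regular}}\psi(u).
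\]
If $\psi$ is irreducible, then $\Sigma(\psi)$ is odd when $\psi$ is linear, and it is $0$ otherwise. So $\Sigma(\psi)\equiv\psi(1)\pmod2$ for all $\psi$.

The restriction of $\rho$ to the $2$-group $U\langle x\rangle$ is fixed by $\kappa$, and hence by multiplication by $\mu$. So it is induced from $U\langle x^2\rangle$, and $\theta_U=\eta+\eta^x$ with $\eta(1)$ odd. Thus $\Sigma(\theta_U)\equiv2\pmod4$.

On the other hand, $\Sigma(\theta_U)$ is $\prod(q_i-1)$ times the average of $\theta$ on regular unipotent elements. For a group with connected centre, such an average is $0$ or $\pm1$; see \cite[\S8.3]{Ca}. In a regular embedding, a character over $\theta$ restricts to an odd number of conjugates of $\theta$. So $\Sigma(\theta_U)$ is zero or odd, a contradiction.

\smallskip\noindent\emph{Step 2. Two cases.}
Let $\theta\in\cE(S,s)$. The group $\langle\sigma,\kappa,\tau\rangle$ fixes $\theta$. So it acts on $\langle s\rangle$ through a group whose order divides $|\bG^{*F}:C_{\bG^*}(s)^F|_2\le2$. If $4\mid o(s)$, then $\tau$ moves the elements of order $4$ and $\sigma$ does not. It follows that $\sigma$ always acts trivially. Hence one of the following holds.
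\begin{itemize}
\item[(I)] $\sigma$ and some $\tau'\in\{\tau,\tau\kappa\}$ act trivially on $\langle s\rangle$.
\item[(II)] $\kappa$ acts trivially on $\langle s\rangle$ and $\tau$ does not. In particular, $s^2\ne1$.
\end{itemize}
We use the following observation on a root of unity $\zeta$:
\begin{equation}\label{eq:root}
\zeta^\kappa\ne-\zeta,\qquad\text{and if $\zeta^{\tau'}=\pm\zeta$, then $\zeta^\sigma=\zeta$.}
\end{equation}
The second assertion holds because the $2$-part of $\zeta$ then has order at most $4$.

\smallskip\noindent\emph{Step 3. $S$ is not $\mathrm{Sp}_{2n}(q)$ with $n\geq1$ and $q\equiv3\pmod4$.}
Otherwise $x$ is diagonal, and $\theta$ extends to a character $\tilde\theta$ of $\tilde S=\mathrm{CSp}_{2n}(q)$. Let $(\tilde\bT,\tilde\lambda)$ belong to the series of $\tilde\theta$, and let $t\in\tilde\bT^F$ induce the same outer automorphism as $x$.

If a Galois automorphism $h$ acts trivially on $\langle s\rangle$, then $\tilde\lambda^h=\xi\tilde\lambda$ for a linear character $\xi$ of $\tilde S/S$. Hence $\tilde\theta^h=\xi\tilde\theta$, since the irreducible characters of $\tilde S$ are determined by their multiplicities in Deligne--Lusztig characters \cite{DM90}. So $h$ fixes $\tilde\theta(g)/\tilde\lambda(t)$ for $g\in tS$. A nonzero value of $\rho$ on $xS$ is therefore a root of unity times an element of $\Q_{o(s)}$. In both cases of Step~2, this contradicts \eqref{eq:signs} and \eqref{eq:root}.

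\smallskip\noindent\emph{Step 4. If $V$ affords $\rho$, then $\dim V^U\equiv2\pmod4$.}
Evaluating a simple root on the coroots of a neighbouring node shows that no root is trivial on the Sylow $2$-subgroup $T_2$ of $T$, apart from the long roots of the groups in Step~3. (In rank one this is checked directly.) So $C_U(T_2)=1$. By the Glauberman correspondence, every irreducible character of $B$ that is nontrivial on $U$ has even degree.

The maps $\psi\mapsto\psi^{\sigma\kappa^{-1}}$, $\psi\mapsto\psi^\tau$ and $\psi\mapsto\mu\psi^\kappa$ generate a $2$-group that fixes the character of $B\langle x\rangle$ on $V/V^U$. If $4\nmid\dim V/V^U$, then this group fixes a constituent $\beta$ with $\beta(1)\equiv2\pmod4$. Then $\beta_B$ is irreducible, and so $\beta^\kappa=\mu\beta\ne\beta$. By Lemma~\ref{lem:iota}(a), $4\mid\iota(\beta)$, which contradicts \eqref{eq:solv}.

\smallskip\noindent\emph{Step 5. The Hecke algebra.}
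By Step~4, $\theta$ lies in a principal series. We recall the theory of \cite{HL} (see also \cite[Chapter~10]{Ca}). The linear characters of $T$ in $V^U$ form one orbit $\Lambda$ under $W=N/T$. They have order $o(s)$ and a common multiplicity $m$, and so $|\Lambda|m\equiv2\pmod4$. Fix $\lambda\in\Lambda$, and let $e_U$ and $e_\lambda$ be the idempotents of $1_U$ and of $\lambda\in\Irr(B)$. Then $V_\lambda=e_\lambda V$ is an irreducible module of dimension $m$ for $\mathcal H=e_\lambda\mathbb CSe_\lambda$.

Let $\Phi_\lambda$ be the relative root system of $C^\circ_{\bG^*}(s)$, with reflection group $R$. The stabilizer of $\lambda$ in $W$ is $W_\lambda=R\rtimes C$, where $C$ is abelian and preserves $\Phi_\lambda^+$. The cocycle of \cite{HL} is trivial \cite{G93}, so $\mathcal H\cong\mathcal H(R)\rtimes C$. Here $\mathcal H(R)$ is an Iwahori--Hecke algebra whose standard generators lie in $\Q(\lambda)S$.

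For $g\in N\langle x\rangle$, put $d_g=|U:U\cap U^g|$ and $t_g=d_g^{1/2}e_Uge_U$. On the stabilizer of $\lambda$ and $\Phi_\lambda^+$ in $N\langle x\rangle$, the map $g\mapsto t_ge_\lambda$ is multiplicative. This follows by induction on length, since the quadratic relation for a simple root outside $\Phi_\lambda$ has no linear term. The stabilizer meets $xN$, and we choose a $2$-element $g\in xN$ in it. Then $z=t_ge_\lambda$ acts on $V_\lambda$ with $2$-power order, and it permutes the standard generators of $\mathcal H(R)$ by conjugation.

Let $y$ be a rational combination of products of these generators. The trace of $z^jy$ on $V_\lambda$ is $d_g^{j/2}$ times a $\Q(\lambda)$-linear combination of values of $\rho$ on $x^jS$. So if $h\in\{\sigma,\kappa,\tau'\}$ fixes $\lambda$, then
\begin{equation}\label{eq:trace}
\tr(z^jy)^h=\epsilon_h^j\tr(z^jy),\qquad\text{where}\quad\epsilon_h=\pm(d_g^{1/2})^h/d_g^{1/2}.
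\end{equation}
By \eqref{eq:signs}, the sign is $-$ for $h=\sigma$ and for $h=\kappa$. Since $\sigma$ fixes $\sqrt r$, we have $\epsilon_\sigma=-1$.

\smallskip\noindent\emph{Step 6. Case \textup{(I)} does not occur.}
Let $E$ be an irreducible $\mathcal H(R)$-submodule of $V_\lambda$, and put $M=\mathrm{Hom}_{\mathcal H(R)}(E,V_\lambda)$. We claim that $\dim M$ is odd. If $\dim E$ is even, this holds because $4\nmid m$. If $\dim E$ is odd, then $M$ affords an irreducible projective representation of a subgroup of the abelian group $C$. The class of its cocycle has order dividing $\dim E$, and the claim follows.

Since $C$ permutes the constituents of $V_\lambda$ transitively, we can choose $g$ so that $z$ stabilizes the isotypic component $E\otimes M$. As $4\nmid\dim E$, the module $E$ is realizable over $\Q$; see \cite[\S9.3]{GP}.

The diagram automorphism induced by $z$ is realized on $E$ by an operator $z_1$ of finite order that is defined over $\Q(\sqrt r)$. Indeed, by taking tensor products we may assume that $R$ is irreducible. A nontrivial diagram automorphism then occurs only in two situations. If $R$ is simply laced, we apply \cite[3.2, 3.3]{Lu}. Otherwise $S=G_2(q)$, $r=3$ and $R=W$, and the two-dimensional modules require only $\sqrt q$ and $\sqrt{3q}$. Since $z_1$ is a scalar multiple of a rational matrix, its Galois conjugates are $\pm z_1$, and $\sigma$ fixes it.

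Now $z$ acts on $E\otimes M$ as $z_1\otimes z_2$, where $z_2$ has finite order. For each $j$, choose $y$ as in Step~5, supported on the block of $E$, with $\tr(z_1^jy)\neq0$ on $E$. Then \eqref{eq:trace} gives
\[
\tr(z_2^j)^\sigma=(-1)^j\tr(z_2^j)\qquad\text{and}\qquad\tr(z_2^j)^{\tau'}=\epsilon^j\tr(z_2^j)
\]
for all $j$, with a fixed sign $\epsilon$. As $\dim M$ is odd, the root of unity $\zeta=\det z_2$ satisfies $\zeta^\sigma=-\zeta$ and $\zeta^{\tau'}=\pm\zeta$. This contradicts \eqref{eq:root}.

\smallskip\noindent\emph{Step 7. Case \textup{(II)} does not occur.}
Here $\tau$ moves $\lambda$, and it commutes with the transitive action of $W$ on $\Lambda$. So $|\Lambda|\equiv2\pmod4$, and $m$ is odd. Thus $\tr z$ is a sum of an odd number of roots of unity of $2$-power order. It is nonzero and fixed by $\kappa$. By \eqref{eq:trace}, $d_g$ is not a square, for every choice of $g$.

Write $g\in xN$ as the product of $x$ and an element with image $w\in W$. Then $d_g=q^{l(w)}$, where $\mathbb F_q$ is the field of definition and $l$ is the length in the absolute Weyl group. So $q$ is not a square, and $w$ has sign $-1$ for every choice of $g$. In particular, all elements of $C$ have sign $+1$.

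Also $x$ is not diagonal, since otherwise we could take $g=x$. As $q$ is not a square, $x$ is a diagonal automorphism times a graph automorphism $\gamma$ of order $2$. The choices for $g$ correspond to the elements $\gamma w$, with $w\in W$, that fix $s$ and preserve the positive roots of $C^\circ_{\bG^*}(s)$. We go through the possible types, twisted or not.

\emph{Type $G_2$.} Here $W_\lambda=R$ has order $2$ or $6$, so all roots of $\Phi_\lambda$ have the same length. But $\gamma w$ interchanges long and short roots, a contradiction.

\emph{Type $E_6$.} After conjugating, we can represent $s$ by a point of the closed fundamental alcove, and $\gamma w$ by a symmetry of the alcove. The symmetry group is $C_3\rtimes\langle\gamma\rangle$, and so $w$ has sign $+1$, a contradiction.

\emph{Type $D_n$, $n\ge4$.} Lift $s$ to an element of $\mathrm{SO}_{2n}$ with coordinates $(a_1,\dots,a_n)$, and let $\gamma$ invert the last coordinate. Suppose that some $a_j$ is $\pm1$, and take the largest $j$ with this value. Then the inversion of the $j$th coordinate is a choice for $\gamma w$, and $w$ has sign $+1$. So no $a_j$ is $\pm1$. The group of even sign changes, which has order $2^{n-1}$ and is normal in $W$, then meets $W_\lambda$ in at most two elements. Hence $2^{n-2}$ divides $|\Lambda|$, a contradiction.

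\emph{Type $A_{n-1}$, $n\ge3$.} Lift $s$ to $\GL_n(q)$ or $\mathrm{GU}_n(q)$. Since $\gamma w$ fixes $s$, the multiset of eigenvalues is stable under $a\mapsto c/a$ for some scalar $c$. We have $\gamma=-w_0$, where $w_0$ is the longest element. So $\gamma w=-w'$, where $w'$ is the involution that maps the positions of $a$ to those of $c/a$ in reverse order. As $w'$ and $w_0$ have opposite signs, $w'$ has two fixed points. That is, there are two eigenvalues $\pm a_0$, with $a_0^2=c$, of odd multiplicity.

Let $2^j=|C|_2$. The Sylow $2$-subgroup of $C$ is cyclic, and it acts freely on the eigenvalues by scalar multiplication. Let $m_1,\dots,m_k$ be the multiplicities in its orbits, and let $\delta$ denote the sum of binary digits. By the order formulas, the $2$-part of the index of the centralizer in $\GL_n(q)$ or $\mathrm{GU}_n(q)$ is at least the $2$-part of the multinomial coefficient of the multiplicities. Therefore
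\begin{equation}\label{eq:digits}
1=\log_2\theta(1)_2\ \ge\ 2^j\sum_i\delta(m_i)-\delta\Bigl(\sum_i m_i\Bigr)-j.
\end{equation}

Suppose that $j=0$. Then the right side counts the carries in the binary addition of the $m_i$. The two odd multiplicities give one carry. Any further eigenvalue $a$ has the same multiplicity as $c/a\neq a$, and this gives another. So $\pm a_0$ are the only eigenvalues, and $s^2=1$, contrary to (II).

Suppose that $j\ge1$. A generator of the Sylow $2$-subgroup of $C$ has sign $(-1)^{\sum m_i}$, and so $\sum m_i$ is even. One $m_i$ is odd, and hence at least two are. Putting $u=\sum\delta(m_i)$, we have $u\ge2$ and $\delta(\sum m_i)\le u-1$. The right side of \eqref{eq:digits} is then at least $(2^j-1)u+1-j\ge2$. This is the final contradiction.
\end{proof}

The following example shows that the bound in Theorem~A is attained at $p=2$, and that a character of twice odd degree can satisfy part of \eqref{eq:signs}.

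\begin{exa}
The spin characters of $2.S_7$ labelled by $(4,3)$ have degree $20$. Their field of values is $\Q(\sqrt6)$ or $\Q(\sqrt{-6})$, depending on the cover. Thus $\iota(\chi)=4=\chi(1)_2$.

The group $\mathrm{PGL}_2(7)$ has a character of degree $6$ that is rational on $\mathrm{PSL}_2(7)$ and has field of values $\Q(\sqrt2)$. The group $\mathrm{PGL}_2(13)$ has a character of degree $14$ that is rational on $\mathrm{PSL}_2(13)$ and has field of values $\Q(\sqrt3)$. So each of the relations $\rho^\sigma=\mu\rho$ and $\rho^\kappa=\mu\rho$ can hold for a real character of twice odd degree. Proposition~\ref{prop:twice} shows that for these groups they cannot hold together.
\end{exa}

\end{document}
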